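\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}[1]{\mathcal{F}(#1)}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\pt}{\mathbin{\widehat{\otimes}_{\pi}}}

\begin{document}

\title[Projective tensor products of some free spaces]{PROJECTIVE TENSOR PRODUCTS OF SOME FREE SPACES AND THE SCHUR PROPERTY}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the projective tensor product of two Banach spaces with the Schur property can fail this property. More precisely, every separable Banach space is isometric to a $1$-complemented subspace of $\F{K}\pt\F{K}$, for some compact metric space $K$ whose Lipschitz-free space $\F{K}$ is a separable dual with the Schur property. We also show that the projective tensor product of two uniformly convex spaces can contain every separable Banach space, and so can fail the Radon-Nikod\'ym property.
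\end{abstract}

\maketitle

\section{Introduction}

All Banach spaces in this article are real. Let $(M,d)$ be a metric space with a base point $0$. The Lipschitz functions from $M$ to $\R$ sending $0$ to $0$, normed by their best Lipschitz constant, form a Banach space $Lip_0(M)$. The evaluations $\delta(x)$, $x\in M$, generate a closed subspace $\F{M}$ of $Lip_0(M)^*$, the Lipschitz-free space over $M$. The map $\delta$ is an isometry, and a Lipschitz map from $M$ to a Banach space which vanishes at $0$ extends to a linear operator on $\F{M}$ with the same norm (see \cite{GK,W}).

Dalet \cite{D1,D2} showed that $\F{M}$ is a dual space when $M$ is proper and either countable or ultrametric. Her method is to separate the points of $M$ by locally constant functions with uniformly bounded Lipschitz constants, and then to apply a theorem of Petun\={\i}n and Pl\={\i}\v{c}ko \cite{PP}. The predual obtained in this way embeds into $c_0$ \cite{K,D2}, which forces $\F{M}$ to have the Schur property (see also \cite{HLP,P}). Aliaga, Gartland, Petitjean and Proch\'azka \cite{AGPP} later proved that the free space over a proper metric space is a dual exactly when the metric space is purely $1$-unrectifiable; \cite{A} is a recent survey. We will use Dalet's method to answer a question about tensor products.

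\medskip

\noindent A Banach space has the Schur property when its weakly convergent sequences converge in norm. Separable dual spaces and reflexive spaces have the Radon-Nikod\'ym property (RNP), whereas a space containing $c_0$ has neither of these two properties.

The projective tensor product $X\pt Y$ of two Banach spaces is the completion of $X\otimes Y$ for the norm
$$\pi(t)=\inf\Big\{\sum_{j=1}^n\norm{x_j}\,\norm{y_j}\ ;\ t=\sum_{j=1}^n x_j\otimes y_j\Big\}.$$
A bounded bilinear map on $X\times Y$ extends to an operator on $X\pt Y$ with the same norm, for which we keep the same name.

\medskip

\noindent Lust \cite{L} proved that the Schur property is stable under injective tensor products. Whether it is stable under projective tensor products is an old question, see Gonz\'alez and Guti\'errez \cite{GG} and Botelho and Rueda \cite{BR}. It arises naturally for free spaces, because $\F{M}\pt Y$ is the predual of the space of $Y^*$-valued Lipschitz maps. In that setting Garc\'{\i}a-Lirola, Petitjean and Rueda Zoca \cite{GPR,P} obtained positive answers with the help of the predual described above and of the approximation property (AP). For the RNP, Diestel and Uhl \cite[Chapter VIII]{DU} proved that $X^*\pt Y^*$ has the RNP if both factors have it and one of them has the AP. In the other direction, Bourgain and Pisier \cite{BP} constructed a space $X$ with the RNP such that $X\pt X$ contains $c_0$. But their space fails the Schur property and does not embed into a separable dual; see \cite{DFS} for an account of these results. Tensor products without finite cotype are studied in \cite{BNR} and the references there. To our knowledge, the question about the Schur property has remained open, and so has the question about the RNP when the factors are separable duals, or reflexive, or even uniformly convex.

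In this article we answer all these questions in the negative. Let $V$ be any separable Banach space. We first show that $V$ is isometric to a $1$-complemented subspace of $X\pt Y$, where $X$ is a subspace of $\ell_p$, $Y$ is a quotient of $\ell_p^*$ and $p>2$ is arbitrary. We then move this copy of $V$ into $\F{K}\pt\F{K}$, where $K$ is a Cantor set designed so that Dalet's method applies to it. In particular $\F{K}$ is a separable dual space with the Schur property.

\section{Uniformly convex spaces}

Throughout this section $2<p<\infty$, the conjugate exponent of $p$ is $p'$, and $V\neq\{0\}$ is a separable Banach space. Our first result reads as follows.

\begin{thm}\label{convex}
There exist a closed subspace $X$ of $\ell_p$ and a quotient $Y$ of $\ell_{p'}$ such that $V$ is isometric to a $1$-complemented subspace of $X\pt Y$.
\end{thm}

\noindent The construction builds on the counterexamples of Enflo \cite{E} and Davie \cite{Da} to the approximation problem. We borrow from them the overlapping blocks, the random choices and the comparison of the normalized traces on consecutive blocks. Here the trace takes its values in $V$, and each block is repeated many times so that all the linear relations of $V$ can be imposed.

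\medskip

\noindent Choose an increasing sequence of finite-dimensional subspaces of $V$ whose union $V_0$ is dense. Let $(v_i)_{i\geq1}$ be a sequence in the unit ball of $V_0$ which contains a dense subset of the unit ball of each of these subspaces, and define
$$q:c_{00}\rightarrow V_0,\qquad q\varphi=\sum_i\varphi_iv_i.$$
In finite dimension, the convex hull of a dense subset of the unit ball contains the open unit ball. Therefore $q$ is onto and
\begin{equation}\label{quotient}
\norm{v}=\inf\{\norm{\varphi}_1\ ;\ \varphi\in c_{00},\ q\varphi=v\}\qquad (v\in V_0).
\end{equation}

For $k\geq1$ let $H_k$ be the Euclidean space of dimension $2^k$ and
$$G_k=\{k\}\times\{1,\dots,k\}\times\{1,\dots,3\cdot2^k\},\qquad G=\bigcup_{k\geq1}G_k.$$
The second coordinate of $g\in G$ is written $i(g)$, and $(e_g)_{g\in G}$ is the canonical basis of $\ell_p(G)$ or $\ell_{p'}(G)$. The Kronecker symbol is written $1_{g=g'}$.

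\begin{lem}\label{random}
There exist $C>0$ and vectors $a_g\in H_k$, $b_g\in H_{k+1}$, for $k\geq1$ and $g\in G_k$, with the following properties, where $\eta_k=C\sqrt{k2^{-k}}$.
\begin{enumerate}
\item For $1\leq i\leq k$, the vectors $(a_g,b_g)$ with $g\in G_k$ and $i(g)=i$ form an orthonormal basis of $H_k\oplus_2H_{k+1}$.
\item For $g,g'\in G_k$ and $g''\in G_{k+1}$,
$$\big|\ip{a_g}{a_{g'}}-\tfrac13 1_{g=g'}\big|\leq\eta_k,\qquad
\big|\ip{b_g}{b_{g'}}-\tfrac23 1_{g=g'}\big|\leq\eta_k,\qquad
|\ip{b_g}{a_{g''}}|\leq\eta_k.$$
\end{enumerate}
\end{lem}

\begin{proof}
We use the concentration of measure in the following form (see \cite[Theorem 5.1.4]{V}). There is an absolute constant $c>0$ such that, if $\theta$ is uniformly distributed on the unit sphere of an $n$-dimensional Euclidean space and $F$ is $2$-Lipschitz on this sphere, then
$$\mathbb{P}\big(|F(\theta)-\E F(\theta)|>s\big)\leq2e^{-cns^2}\qquad(s>0).$$

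Choose the orthonormal bases in (1) independently, according to the Haar measure, and put $\theta_g=(a_g,b_g)$. Let $g\in G_k$. The quantities $\norm{a_g}^2$ and $\norm{b_g}^2$ are $2$-Lipschitz functions of $\theta_g$, with means $\frac13$ and $\frac23$. In the remaining inequalities of (2) we condition on the other vector, $\theta_{g'}$ or $\theta_{g''}$. Then $\theta_g$ is uniformly distributed on the unit sphere of $H_k\oplus_2H_{k+1}$ or of one of its hyperplanes, and the scalar product is a linear form in $\theta_g$ of norm at most $1$. All these spaces have dimension at least $2^k$, so each inequality fails with probability at most $2e^{-cC^2k}$.

Since $|G_k|=3k2^k\leq6^k$, there are at most $8\cdot36^k$ inequalities for a given $k$. It is thus enough to take $C$ so large that $\sum_{k\geq1}16\cdot36^ke^{-cC^2k}<1$.
\end{proof}

\noindent We can now define the two spaces. For $k\geq2$ and $h\in H_k$ set
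$$\alpha_kh=\sum_{g\in G_k}\ip{a_g}{h}e_g,\qquad \beta_kh=\sum_{g\in G_{k-1}}\ip{b_g}{h}e_g.$$
If $\varphi\in c_{00}$ and $x\in\R^G$, we denote by $\varphi\cdot x$ the function $g\mapsto\varphi_{i(g)}x(g)$.

\begin{defn}
Let $k\geq2$. A pair $(\varphi,\psi)$ of elements of $c_{00}$ is $k$-admissible if both are supported in $\{1,\dots,k-1\}$ and $q\varphi=q\psi$. For such a pair and $h\in H_k$ we put
$$x_k(\varphi,\psi,h)=\varphi\cdot\beta_kh+\psi\cdot\alpha_kh.$$
Let $X_0$ be the linear span of all these vectors and $X$ its closure in $\ell_p(G)$.
\end{defn}

\noindent By H\"older's inequality, the bilinear map
$$B:\ell_p(G)\times\ell_{p'}(G)\rightarrow V,\qquad B(x,y)=\sum_{g\in G}x(g)y(g)v_{i(g)}$$
has norm at most $1$. Let
$$N=\{y\in\ell_{p'}(G)\ ;\ B(x,y)=0\textrm{ for all }x\in X\},\qquad Y=\ell_{p'}(G)/N.$$
The class of $y$ is written $[y]$, and $Y_0$ is the linear span of the $[e_g]$. The map $B$ induces a bilinear map of norm at most $1$ from $X\times Y$ to $V$, still denoted by $B$.

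\begin{lem}\label{relations}
Let $x=x_k(\varphi,\psi,h)$, $l\geq2$ and $h'\in H_l$. Then
$$B(x,\alpha_lh')=B(x,\beta_lh')=\left\{\begin{array}{ll}\ip{h}{h'}\,q\varphi&\textrm{if }l=k,\\0&\textrm{otherwise.}\end{array}\right.$$
In particular $[\alpha_lh']=[\beta_lh']$.
\end{lem}

\begin{proof}
In each block we first sum over the $g$ with a given value of $i(g)$, and we apply Parseval's identity to the basis of Lemma \ref{random} (1). For $l=k$ this gives
$$B(x,\alpha_kh')=\sum_{i\leq k}\psi_i\ip{h}{h'}v_i=\ip{h}{h'}\,q\psi,\qquad
B(x,\beta_kh')=\sum_{i\leq k-1}\varphi_i\ip{h}{h'}v_i=\ip{h}{h'}\,q\varphi,$$
and $q\varphi=q\psi$. For $B(x,\alpha_{k-1}h')$ the inner sums are the scalar product of $(0,h)$ and $(h',0)$, and for $B(x,\beta_{k+1}h')$ they are the scalar product of $(h,0)$ and $(0,h')$. So these two terms vanish. In all other cases the supports are disjoint.
\end{proof}

\noindent Let $(h_j)_{j\leq2^k}$ be an orthonormal basis of $H_k$. To a $k$-admissible pair we associate the tensor
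$$t_k(\varphi,\psi)=2^{-k}\sum_{j=1}^{2^k}x_k(\varphi,\psi,h_j)\otimes[\alpha_kh_j]\in X_0\otimes Y_0.$$
It depends linearly on the pair $(\varphi,\psi)$, and Lemma \ref{relations} gives
\begin{equation}\label{trace}
B(t_k(\varphi,\psi))=q\varphi.
\end{equation}

For the next section it is important to know where these tensors can be estimated. For $k\geq2$ consider the finite-dimensional spaces
$$X_k=\{x\in X_0\ ;\ \operatorname{supp}x\subset G_{k-1}\cup G_k\cup G_{k+1}\},\qquad
Y_k=\operatorname{span}\{[e_g]\ ;\ g\in G_{k-1}\cup G_k\}.$$
They span $X_0$ and $Y_0$ respectively. We write $\pi_k$ for the norm of $X_k\pt Y_k$.

\begin{lem}\label{estimates}
There is a summable sequence $(\varepsilon_k)_{k\geq2}$ such that the following holds. If $(\varphi,\psi)$ is $k$-admissible and $m=\max(\norm{\varphi}_\infty,\norm{\psi}_\infty)$, then $t_k(\varphi,\psi)$ and $t_{k+1}(\varphi,\varphi)-t_k(\varphi,\varphi)$ belong to $X_k\otimes Y_k$, and
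\begin{align}
\pi_k\big(t_k(\varphi,\psi)\big)&\leq\min(\norm{\varphi}_1,\norm{\psi}_1)+m\varepsilon_k,\label{size}\\
\pi_k\big(t_{k+1}(\varphi,\varphi)-t_k(\varphi,\varphi)\big)&\leq m(\varepsilon_k+\varepsilon_{k+1}).\label{step}
\end{align}
\end{lem}

\begin{proof}
Set
$$r_k=\eta_{k-1}(2|G_k|)^{1/p},\qquad\varepsilon_k=2^{-k}|G_k|\,r_k.$$
Then $\varepsilon_k=O\big(k^{2}\,2^{k(1/p-1/2)}\big)$, which is summable because $p>2$.

Expand $[\alpha_kh_j]=[\beta_kh_j]$ along the $[e_g]$ in the two possible ways. As $x_k(\varphi,\psi,h)$ is linear in $h$, we obtain
\begin{align}
t_k(\varphi,\psi)&=2^{-k}\sum_{g\in G_k}x_k(\varphi,\psi,a_g)\otimes[e_g],\label{first}\\
t_k(\varphi,\psi)&=2^{-k}\sum_{g\in G_{k-1}}x_k(\varphi,\psi,b_g)\otimes[e_g].\label{second}
\end{align}
The sequence $(\eta_k)$ is non-increasing. So by Lemma \ref{random} (2), the vectors
\begin{equation}\label{errors}
x_k(\varphi,\psi,a_g)-\tfrac13\psi_{i(g)}e_g\quad(g\in G_k),\qquad
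x_k(\varphi,\psi,b_g)-\tfrac23\varphi_{i(g)}e_g\quad(g\in G_{k-1})
\end{equation}
have all their coordinates bounded by $m\eta_{k-1}$. They are supported in $G_{k-1}\cup G_k$, hence their norm in $\ell_p(G)$ is at most $mr_k$.

Note that $\norm{[e_g]}\leq1$, and that each $i\leq k$ is equal to $i(g)$ for $3\cdot2^k$ elements $g$ of $G_k$. It follows from \eqref{first} that
$$\pi_k\big(t_k(\varphi,\psi)\big)\leq2^{-k}\sum_{g\in G_k}\big(\tfrac13|\psi_{i(g)}|+mr_k\big)=\norm{\psi}_1+m\varepsilon_k,$$
and from \eqref{second} that
$$\pi_k\big(t_k(\varphi,\psi)\big)\leq2^{-k}\sum_{g\in G_{k-1}}\big(\tfrac23|\varphi_{i(g)}|+mr_k\big)\leq\norm{\varphi}_1+m\varepsilon_k.$$
This proves \eqref{size}.

Finally, \eqref{second} at rank $k+1$ and \eqref{first} at rank $k$ yield
$$t_{k+1}(\varphi,\varphi)-t_k(\varphi,\varphi)=\sum_{g\in G_k}\Big(2^{-k-1}x_{k+1}(\varphi,\varphi,b_g)-2^{-k}x_k(\varphi,\varphi,a_g)\Big)\otimes[e_g].$$
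Each vector in parentheses belongs to $X_k$. Since $2^{-k-1}\cdot\frac23=2^{-k}\cdot\frac13$, the multiples of $e_g$ appearing in \eqref{errors} cancel, and this vector has norm at most $m(2^{-k-1}r_{k+1}+2^{-k}r_k)$. Summing over $G_k$ gives \eqref{step}.
\end{proof}

\noindent The following proposition will give both of our theorems. The maps $L$ and $L'$ in its statement are not assumed to be bounded.

\begin{prop}\label{transfer}
Let $E$, $E'$ be Banach spaces and let $S:E\rightarrow X$, $S':E'\rightarrow Y$ be operators of norm at most $1$. Assume that there are linear maps $L:X_0\rightarrow E$, $L':Y_0\rightarrow E'$ and a sequence $(\lambda_k)$ tending to $1$ such that
\begin{enumerate}
\item $SLx=x$ for $x\in X_0$ and $S'L'y=y$ for $y\in Y_0$,
\item $\norm{L_{|X_k}}\leq\lambda_k$ and $\norm{L'_{|Y_k}}\leq\lambda_k$ for every $k\geq2$.
\end{enumerate}
Then $V$ is isometric to a $1$-complemented subspace of $E\pt E'$.
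\end{prop}

\begin{proof}
The linear map $L\otimes L'$ is defined on $X_0\otimes Y_0$, and it has norm at most $\lambda_k^2$ from $(X_k\otimes Y_k,\pi_k)$ to $E\pt E'$. Let $\varphi\in c_{00}$. The pair $(\varphi,\varphi)$ is $k$-admissible for $k$ large enough, and by \eqref{step} the limit
$$\Theta\varphi=\lim_{k\rightarrow\infty}(L\otimes L')\,t_k(\varphi,\varphi)$$
exists in $E\pt E'$. The map $\Theta$ is linear, and $\norm{\Theta\varphi}\leq\norm{\varphi}_1$ by \eqref{size}.

Assume that $q\varphi=0$. Then $(\varphi,0)$ and $(0,\varphi)$ are also $k$-admissible for $k$ large enough, and
$$t_k(\varphi,\varphi)=t_k(\varphi,0)+t_k(0,\varphi).$$
Applying \eqref{size} to each term we get $\pi_k(t_k(\varphi,\varphi))\leq2\norm{\varphi}_\infty\varepsilon_k$, so $\Theta\varphi=0$.

Hence $\Theta=Jq$ for a linear map $J$ on $V_0$. By \eqref{quotient}, $J$ extends to an operator from $V$ to $E\pt E'$ of norm at most $1$. The operator
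$$P=B\circ(S\otimes S'):E\pt E'\rightarrow V$$
also has norm at most $1$, and \eqref{trace} shows that $P\Theta\varphi=q\varphi$. Thus $PJ$ is the identity of $V$. We conclude that $J$ is an isometry and that $JP$ is a projection of norm $1$ onto its range.
\end{proof}

\begin{proof}[Proof of Theorem \ref{convex}]
Apply Proposition \ref{transfer} with $E=X$ and $E'=Y$, taking for $S$, $S'$ the identity maps and for $L$, $L'$ the inclusions.
\end{proof}

\begin{cor}
There exists a separable uniformly convex space $Z$ such that $Z\pt Z$ contains an isometric copy of every separable Banach space. In particular $Z\pt Z$ fails the RNP, is not weakly sequentially complete and is not isomorphic to a dual space.
\end{cor}

\begin{proof}
Take $V=C[0,1]$ and $Z=X\oplus_2Y$. Then $X\pt Y$ is isometric to a $1$-complemented subspace of $Z\pt Z$. The last three assertions hold for any separable space containing $c_0$.
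\end{proof}

\section{Compact metric spaces}

For a compact pointed metric space $(K,d)$, let $lip_0(K)$ be the set of those $f\in Lip_0(K)$ for which $|f(x)-f(y)|/d(x,y)$ tends to $0$ uniformly as $d(x,y)$ tends to $0$. The aim of this section is our main result.

\begin{thm}\label{main}
Let $V\neq\{0\}$ be a separable Banach space. There exists a metric space $K$, homeomorphic to the Cantor set, such that
\begin{enumerate}
\item $\F{K}$ is isometric to $lip_0(K)^*$ and has the Schur property and the RNP,
\item $V$ is isometric to a $1$-complemented subspace of $\F{K}\pt\F{K}$.
\end{enumerate}
\end{thm}

\noindent The first assertion will come from Dalet's method, which we now recall.

\begin{defn}
The space $lip_0(K)$ separates points uniformly if, for some constant $c$, one can find for any $x,y\in K$ a $c$-Lipschitz function $f\in lip_0(K)$ such that $|f(x)-f(y)|=d(x,y)$.
\end{defn}

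\begin{lem}\label{dalet}
Let $K$ be a compact metric space such that $lip_0(K)$ separates points uniformly. Then $\F{K}$ is isometric to $lip_0(K)^*$ and has the Schur property and the RNP.
\end{lem}

\begin{proof}
This is known, and we only indicate where each step can be found. By \cite[Lemmas 2.4 and 2.5]{D2}, the closed subspace $lip_0(K)$ of $\F{K}^*$ consists of norm-attaining functionals and separates the points of $\F{K}$. As $\F{K}$ is separable, the theorem of Petun\={\i}n and Pl\={\i}\v{c}ko \cite{PP} says that it is isometric to $lip_0(K)^*$ (see also \cite[Theorem 3.3.3]{W}). So it has the RNP. Moreover $lip_0(K)$ is isomorphic to a subspace of $c_0$, by \cite[Theorem 6.6]{K} or \cite[Lemma 3.5]{D2}. Subspaces of $c_0$ have the Dunford-Pettis property and do not contain $\ell_1$, so their duals have the Schur property (see \cite{Di}).
\end{proof}

\noindent It remains to find a compact set which satisfies this criterion and to which Proposition \ref{transfer} applies. Godefroy and Kalton \cite{GK} lift a separable Banach space linearly into its free space by averaging derivatives over an infinite product of intervals. This idea was applied to compact convex sets by Godefroy and Ozawa \cite{GO}, and to products of Cantor sets of positive measure by H\'ajek, Lancien and Perneck\'a \cite{HLP}. We replace the intervals by finite arithmetic progressions. This creates many locally constant functions. The lifting need no longer be bounded, but it remains almost isometric on each member of a prescribed sequence of finite-dimensional subspaces.

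\begin{prop}\label{lifting}
Let $Z$ be an infinite-dimensional Banach space and let $(W_k)_{k\geq2}$ be non-zero finite-dimensional subspaces whose linear span $Z_0$ is dense. Assume that the functionals which vanish on all but finitely many $W_k$ are norm dense in $Z^*$. Then there exist a subset $K$ of $Z$, containing $0$ and homeomorphic to the Cantor set, and a linear map $L:Z_0\rightarrow\F{K}$ such that
\begin{enumerate}
\item $lip_0(K)$ separates points uniformly,
\item $QLz=z$ for $z\in Z_0$, where $Q:\F{K}\rightarrow Z$ is the operator of norm $1$ defined by $Q\delta(x)=x$,
\item $\norm{Lz}\leq(1+3/k)\norm{z}$ for $z\in W_k$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $Z$ is separable, there is a countable subset $D$ of the unit ball of $Z^*$ such that $\norm{z}=\sup_{f\in D}|f(z)|$ for every $z\in Z$, and such that each $f\in D$ vanishes on all but finitely many $W_k$. The biorthogonalization procedure of Markushevich (see \cite[Chapter 1]{HMVZ}) provides a biorthogonal system $(z_i,z_i^*)_{i\geq1}$ with
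$$\norm{z_i}=1,\qquad\operatorname{span}\{z_i\ ;\ i\geq1\}=Z_0,\qquad\operatorname{span}\{z_i^*\ ;\ i\geq1\}=\operatorname{span}D.$$
Let $I_k$ be the set of those $i$ for which $z_i^*$ does not vanish on $W_k$. Each $I_k$ is finite, $W_k\subset\operatorname{span}\{z_i\ ;\ i\in I_k\}$, and each $i$ belongs to finitely many $I_k$.

For $z\in Z_0$ put $|z|=\sum_i2^i|z_i^*(z)|$, so that $\norm{z}\leq|z|$, and let
$$A_k=\max\{|z|\ ;\ z\in W_k,\ \norm{z}=1\}\geq1,\qquad\tau_k=\frac{1}{kA_k^2}.$$
For every $i$ we can choose an integer $n_i\geq1$ so large that $s_i=2^{-i}/n_i$ satisfies $s_i\leq\tau_k/(k|I_k|)$ for the finitely many $k$ such that $i\in I_k$. Then
\begin{equation}\label{mesh}
\sum_{i\in I_k}s_i\leq\frac{\tau_k}{k}\qquad(k\geq2).
\end{equation}
Now define
$$K=\Big\{\sum_{i=1}^\infty m_is_iz_i\ ;\ m_i\in\Z,\ |m_i|\leq2n_i\Big\}.$$
These series converge uniformly and $(z_i,z_i^*)$ is biorthogonal. So $K$ is a continuous injective image of $\prod_i\{-2n_i,\dots,2n_i\}$, hence is homeomorphic to the Cantor set.

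\medskip

\noindent Let us prove (1). Each $f\in D$ is a finite combination of the $z_i^*$, so it takes finitely many values on $K$. Its level sets in $K$ are disjoint and compact, hence at positive distance from each other. Thus $f(x)=f(y)$ as soon as $x,y\in K$ are close enough, and $f_{|K}\in lip_0(K)$. Given $x\neq y$ in $K$, choose $f\in D$ with $|f(x-y)|\geq\frac12\norm{x-y}$. A multiple of $f$ is $2$-Lipschitz and satisfies $|f(x)-f(y)|=\norm{x-y}$.

\medskip

\noindent We turn to the definition of $L$. Let $\xi=\sum_i\xi_is_iz_i$, where the random variables $\xi_i$ are independent and $\xi_i$ is uniformly distributed on $\{-n_i,\dots,n_i\}$. Let $\Lambda$ be the set of finite sums $\sum_im_is_iz_i$ with $m_i\in\Z$ and $|m_i|\leq n_i$. For $w\in\Lambda$ the point $\xi+w$ lies in $K$, so we can consider the Bochner integral
$$\mu(w)=\E\,\delta(\xi+w)\in\F{K}.$$
Clearly $\norm{\mu(w)-\mu(0)}\leq\norm{w}$ and $Q(\mu(w)-\mu(0))=w$. Define $L$ on $Z_0$ by linearity and
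$$Lz_i=\frac{\mu(s_iz_i)-\mu(0)}{s_i}.$$
Then $\norm{Lz_i}\leq1$ and (2) holds.

\medskip

\noindent We claim that
\begin{equation}\label{quadratic}
\norm{Lw}\leq\norm{w}+|w|^2\qquad(w\in\Lambda).
\end{equation}
Suppose first that $u=\sum_jm_js_jz_j$ and $u+s_iz_i$ both belong to $\Lambda$. The function $\Delta(x)=\delta(x+s_iz_i)-\delta(x)$ is defined on the ranges of $\xi$ and $\xi+u$, where it has norm $s_i$. Moreover
$$\mu(u+s_iz_i)-\mu(u)-s_iLz_i=\E\Delta(\xi+u)-\E\Delta(\xi).$$
The difference between the laws of $\xi_j+m_j$ and $\xi_j$ has total variation norm $2|m_j|/(2n_j+1)\leq|m_j|/n_j$. So the difference between the laws of $\xi+u$ and $\xi$ has total variation norm at most $\sum_j|m_j|/n_j=|u|$, and
\begin{equation}\label{onestep}
\norm{\mu(u+s_iz_i)-\mu(u)-s_iLz_i}\leq s_i|u|.
\end{equation}
Now let $w\in\Lambda$. Join $0$ to $w$ by steps of the form $\pm s_iz_i$, moving monotonically in each coordinate. All the points $u$ of this path belong to $\Lambda$ and satisfy $|u|\leq|w|$, and the sum of the lengths of the steps is $\sum_i|z_i^*(w)|\leq|w|$. Adding the estimates \eqref{onestep} we get $\norm{\mu(w)-\mu(0)-Lw}\leq|w|^2$, which proves \eqref{quadratic}.

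\medskip

\noindent Finally, let $z\in W_k$ with $\norm{z}=1$. Let $w$ be obtained from $\tau_kz$ by rounding its $i$-th coordinate towards zero to an integer multiple of $s_i$, for each $i\in I_k$. Then $|w|\leq\tau_kA_k\leq1$. In particular $|z_i^*(w)|\leq2^{-i}=n_is_i$ for all $i$, so $w\in\Lambda$. Since $\norm{z_i}=1$ and $\norm{Lz_i}\leq1$, it follows from \eqref{mesh} that $\norm{\tau_kz-w}$ and $\norm{L(\tau_kz-w)}$ are both at most $\tau_k/k$. By \eqref{quadratic},
$$\tau_k\norm{Lz}\leq\norm{w}+|w|^2+\frac{\tau_k}{k}\leq\tau_k+\tau_k^2A_k^2+\frac{2\tau_k}{k}=\tau_k\Big(1+\frac3k\Big).$$
This is (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $p>2$ and let $X$, $Y$, $X_k$, $Y_k$ be the spaces associated with $V$ in Section 2. Set $Z=X\oplus_2Y$ and $W_k=X_k\oplus Y_k$. Then $Z_0=X_0\oplus Y_0$ is dense in $Z$. Since $(0,0,h)\mapsto0$ and $V\neq\{0\}$, we may discard the zero terms of $(v_i)$ and assume $v_1\neq0$. The vectors $x_k(\varphi,\varphi,h)$, where $\varphi$ is the first unit vector of $c_{00}$ and $h\neq0$, then show that no $W_k$ is zero and that $Z$ is infinite-dimensional.

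Let us check the hypothesis on $Z^*$. The restrictions to $X$ of the finitely supported elements of $\ell_{p'}(G)$ are dense in $X^*$, and each of them vanishes on $X_k$ for $k$ large enough. On the other hand, $N$ is the annihilator in $\ell_{p'}(G)$ of the set of vectors
$$\big(v^*(v_{i(g)})\,x(g)\big)_{g\in G}\in\ell_p(G),\qquad x\in X_0,\ v^*\in V^*.$$
By the Hahn-Banach theorem, their linear span is dense in $N^\perp=Y^*$. They are finitely supported, so each of them vanishes on $Y_k$ for $k$ large enough.

Thus Proposition \ref{lifting} provides $K$, $L$ and $Q$. Assertion (1) follows from Lemma \ref{dalet}. For (2), we apply Proposition \ref{transfer} with $E=E'=\F{K}$ and $\lambda_k=1+3/k$. The operators $S$ and $S'$ are the two coordinates of $Q$, and the two liftings are the restrictions of $L$ to $X_0$ and to $Y_0$.
\end{proof}

\noindent With $V=C[0,1]$ we obtain the announced counterexample.

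\begin{cor}\label{schur}
There exists a separable dual space $E$ with the Schur property such that $E\pt E$ contains an isometric copy of every separable Banach space. In particular $E\pt E$ has neither the Schur property nor the RNP. The space $E$ can be taken to be the Lipschitz-free space over a compact metric space.
\end{cor}

\begin{rem}
The symmetric projective square of $E$ fails the Schur property and the RNP as well. Indeed, let $\sigma$ be the flip on $E\pt E$, and let $J$, $P$ be as in the proof of Proposition \ref{transfer}. In the proof of Theorem \ref{main} we have $SL=0$ on $Y_0$, so $P\sigma J=0$. Hence $P(J+\sigma J)$ is the identity of $V$, and $J+\sigma J$ embeds $V$ isomorphically into the space of symmetric tensors.
\end{rem}

\begin{rem}
By the theorem of Diestel and Uhl quoted in the introduction, the space $E$ of Corollary \ref{schur} cannot have the AP. So the compact space can be neither countable nor ultrametric, since in these cases its free space has the metric approximation property \cite{D1,D2}. Our method does not decide whether $X\pt Y$ has the Schur property when $X$ and $Y$ have both the Schur property and the AP.
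\end{rem}

\end{document}
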